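# Quantitative nondivergence without exterior powers, and linear forms on arbitrary analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a nondivergence estimate for an arbitrary finite family of good functions. The number of linear variables does not appear in it, and its only arithmetic input is the size of a sumset. On every analytic manifold it determines the irrationality measure function of almost every point up to a logarithmic factor, and the method gives the Hausdorff dimension of every level set of the Diophantine exponent. It also yields Sprindžuk's theorem uniformly in the degree. Two problems of Kleinbock on Groshev-type dividing lines are answered in the negative.

## 0. Introduction

In 1965 Sprindžuk [Sp] proved Mahler's conjecture that almost no point of the curve $(x,\dots,x^n)$ is very well approximable. Kleinbock and Margulis [KM] extended this to all nondegenerate manifolds, by means of a measure estimate for polynomial-like trajectories in the space of lattices. Kleinbock [K] sharpened that estimate. He deduced that a manifold inherits its Diophantine exponent from the affine subspace in which it is nondegenerate.

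These estimates are proved by induction on the rank of a subgroup of $\mathbb Z^{n+1}$, which has two costs. First, the hypotheses must be checked in every exterior power, so the formula of [K] for the exponent of a subspace involves a sequence of higher order exponents. Second, the constants grow exponentially with $n$. The purpose of this paper is to remove both costs in the case of one linear form.

Write $\lambda$ for Lebesgue measure and $\|F\|_B=\sup_B|F|$. For a set $\mathcal A$ of functions, let $\Sigma_K\mathcal A$ be the set of sums of at most $K$ elements of $\mathcal A$, with repetitions allowed. Good functions are defined in §1; polynomials are the basic example.

**Theorem 0.1.** *Let $B\subset\mathbb R^d$ be a ball, and let $\mathcal A=-\mathcal A\ni0$ be a finite set of continuous functions which are $(C,\alpha)$-good on $7B$. Suppose that $R\ge8$ and $k\in\mathbb N$ satisfy*
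$$\#\,\Sigma_{kR^2}\mathcal A<R^{k-1}.\tag{0.1}$$
*Then for every $\rho>0$,*
$$\lambda\big(\{x\in B: |F(x)|\le\rho R^{-k}\text{ for some }F\in\mathcal A\text{ with }\|F\|_B>\rho\}\big)\le \mathrm{const}(d)\,kCR^{-\alpha}\lambda(B).$$

Informally, the box principle produces values of size about $\rho/\#\mathcal A$, and at most points nothing much smaller occurs, provided that sums of elements of $\mathcal A$ are not much more numerous than $\mathcal A$ itself. The proof takes less than a page.

We turn to the applications. All norms of vectors are supremum norms. For $\mathbf v=(p,\mathbf q)\in\mathbb Z^{n+1}$ and $\mathbf y\in\mathbb R^n$, put $\mathbf v(\mathbf y)=p+\mathbf y\mathbf q$ and
$$\psi_{\mathbf y}(H)=\min_{0<\|\mathbf v\|\le H}|\mathbf v(\mathbf y)|.$$
The exponent $\omega(\mathbf y)$ is the supremum of $w>0$ for which $|\mathbf v(\mathbf y)|<\|\mathbf v\|^{-w}$ has infinitely many solutions. The multiplicative exponent $\omega^\times(\mathbf y)$ is defined in the same way, with $\Pi_+(\mathbf q)^{-w/n}$ on the right, where $\Pi_+(\mathbf q)=\prod_i\max(1,|q_i|)$.

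Let $\mathcal L\subset\mathbb R^n$ be an affine subspace of dimension $s\ge1$. We always assume that it lies in no rational hyperplane, since otherwise all exponents on it are infinite. As in [K], parametrize it by $\mathbf x\mapsto(\mathbf x,\tilde{\mathbf x}A)$, where $\tilde{\mathbf x}=(1,\mathbf x)$. Then
$$\|\mathbf v\|_{\mathcal L}:=\|(I_{s+1}\ \ A)\mathbf v\|$$
is the size of $\mathbf v$ as an affine function on $\mathcal L$. Replacing $|\mathbf v(\mathbf y)|$ by $\|\mathbf v\|_{\mathcal L}$ in the two definitions above gives the usual exponent $\omega(A)$ and a number $\omega^\times_{\mathcal L}$. Both are taken to be $0$ when $\mathcal L=\mathbb R^n$. Finally, put
$$N(H,h)=\#\{\mathbf v\in\mathbb Z^{n+1}:\|\mathbf v\|\le H,\ \|\mathbf v\|_{\mathcal L}\le h\},\qquad \Psi_{\mathcal L}(H)=\min_{0<\|\mathbf v\|\le H}\frac{\|\mathbf v\|_{\mathcal L}}{N(H,\|\mathbf v\|_{\mathcal L})}.$$
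For $\mathcal L=\mathbb R^n$ one has $\Psi_{\mathcal L}(H)\asymp H^{-n}$.

**Theorem 0.2.** *Let $\mathcal M$ be a submanifold nondegenerate in $\mathcal L$. For almost every $\mathbf y\in\mathcal M$ there is $c>0$ such that, for all large $H$,*
$$\Psi_{\mathcal L}(2H)(\log H)^{-c}\le\psi_{\mathbf y}(H)\le c\,\Psi_{\mathcal L}(H/2).\tag{0.2}$$
*Moreover, for almost every $\mathbf y\in\mathcal M$,*
$$\omega(\mathbf y)=\max\big(n,\omega(A)\big),\qquad \omega^\times(\mathbf y)=\max(n,\omega^\times_{\mathcal L}).\tag{0.3}$$

For $\mathcal L=\mathbb R^n$, (0.3) is the Baker–Sprindžuk conjecture, proved in [KM]. In general its first formula says that the higher order exponents never matter, which is the question of [K, §6.1]. That formula was proved in [K] when the rows or the columns of $A$ are rationally proportional. The extremality criterion contained in it is due to Huang [H2], and we claim no priority for it. For earlier multiplicative results on subspaces see [Zh, CSTY].

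Two problems are left open in [K, §6.5]. One is to find the "dividing line" in Groshev's theorem for an arbitrary $\mathcal L$. The other is to decide whether nondegenerate submanifolds inherit it. By (0.2), both have positive answers up to a power of the logarithm. The exact versions turn out to fail. Let $\mathcal W$ be the set of $\mathbf y$ for which $|\mathbf v(\mathbf y)|\le\|\mathbf q\|^{-10}$ has infinitely many solutions.

**Theorem 0.3.** *(a) For every measurable $S\subset[0,1]$ there is a line $\{(x,a_0+a_1x)\}\subset\mathbb R^2$ such that $\{x:(x,a_0+a_1x)\in\mathcal W\}$ equals $S$ up to a null set.*

*(b) There are a plane $\mathcal L\subset\mathbb R^3$ and an arc of a parabola $\mathcal M\subset\mathcal L$ such that $\mathcal W$ contains every point of $\mathcal M$ and almost no point of $\mathcal L$.*

Write $\omega(\mathcal L)=\max(n,\omega(A))$. By [K, Theorem 0.3], this is the smallest value of $\omega$ on any manifold nondegenerate in $\mathcal L$. The next theorem describes all the larger values.

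**Theorem 0.4.** *Let $\mathcal M\subset\mathbb R^n$ be any connected real analytic submanifold of dimension $d\ge1$, and let $\mathcal L$ be its affine span. For every real $v>\omega(\mathcal L)$,*
$$\dim\{\mathbf y\in\mathcal M:\omega(\mathbf y)=v\}=\dim\{\mathbf y\in\mathcal M:\omega(\mathbf y)\ge v\}=d-1+\frac{n+1}{v+1}.$$

Thus the subspace decides where the spectrum begins and has no further influence. When $\omega(\mathcal L)>n$, the dimension jumps at $v=\omega(\mathcal L)$.

For $\mathcal L=\mathbb R^n$ the formula is the generalized Baker–Schmidt conjecture in dimension form; see [H1, HSS] for its history. The lower bound is due to Baker and Schmidt [BS] for the Veronese curve, and to Dickinson and Dodson [DD] for extremal manifolds. Published upper bounds cover the Veronese curve [Be], planar curves [Ba, H1], and manifolds satisfying Hessian conditions, such as the hypersurfaces of [HSS]. Theorem 0.4 assumes neither extremality nor curvature.

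Since $n$ does not occur in Theorem 0.1, we may also let it tend to infinity.

**Theorem 0.5.** *Let $d\ge1$ and $n_m=\binom{m+d}{d}-1$. For almost every $\mathbf x\in\mathbb R^d$ and every $\varepsilon>0$, all but finitely many nonconstant $P\in\mathbb Z[X_1,\dots,X_d]$ satisfy*
$$|P(\mathbf x)|>(m^{d+1}H)^{-(1+\varepsilon)n_m},$$
*where $m$ is the total degree of $P$ and $H$ is its height.*

The exponent $n_m$ is the one given by the box principle, so it cannot be lowered. For $d=1$, the best uniform bounds that we know of have $2+\varepsilon$ in place of $1+\varepsilon$ in front of $m\log H$; see [Am] and [Bu, Ch. 8]. For general $d$ the theorem sharpens the bound $\exp(-c(m+\log H)^{d+1})$ conjectured by Chudnovsky. That bound was proved by Amoroso [Ao] over $\mathbb C$ and by Mikhailov [Mi] over $\mathbb R$.

In §1 we recall the terminology and state general forms of Theorems 0.1 and 0.2, which are proved in §2 and §3. Theorems 0.3, 0.4 and 0.5 are proved in §4, §5 and §6. The last section lists some questions.

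## 1. Preliminaries and the general statements

We follow [K, §1]. A metric space $X$ is *$b$-Besicovitch* if the following holds: whenever each point of a bounded set is the center of a given open ball, a countable subfamily of these balls covers the set with multiplicity at most $b$. Euclidean spaces have this property.

A Radon measure $\mu$ is *$D$-Federer on $U$* if $\mu(B(x,3r))\le D\mu(B(x,r))$ whenever $x\in\operatorname{supp}\mu$ and $B(x,3r)\subset U$. Put $\|F\|_{\mu,B}=\sup_{B\cap\operatorname{supp}\mu}|F|$. A function $F$ is *$(C,\alpha)$-good on $U$* if, for each ball $B\subset U$ centered in $\operatorname{supp}\mu$ and each $\varepsilon>0$,
$$\mu(\{x\in B:|F(x)|<\varepsilon\})\le C\big(\varepsilon/\|F\|_{\mu,B}\big)^\alpha\mu(B).$$
By the Remez inequality of [BG], polynomials of degree at most $m$ on $\mathbb R^d$ are $(4d,1/m)$-good for $\lambda$.

**Theorem 1.1.** *Let $X$ be $b$-Besicovitch, let $B$ be a ball centered in $\operatorname{supp}\mu$, and let $\mu$ be $D$-Federer on $7B$. Let $\mathcal A=-\mathcal A\ni0$ be a finite set of continuous functions which are $(C,\alpha)$-good on $7B$. If $R\ge8$ and (0.1) holds, then for every $\rho>0$,*
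$$\mu\big(\{x\in B: |F(x)|\le\rho R^{-k}\text{ for some }F\in\mathcal A\text{ with }\|F\|_{\mu,B}>\rho\}\big)\le kCbD^2R^{-\alpha}\mu(B).$$

Let $\mathbf f:X\to\mathcal L$ be continuous. The pair $(\mathbf f,\mu)$ is *good* if almost every point has a neighborhood on which all linear combinations of $1,f_1,\dots,f_n$ are $(C,\alpha)$-good, for some $C,\alpha$. It is *nonplanar in $\mathcal L$* if $\mathbf f(B\cap\operatorname{supp}\mu)$ spans $\mathcal L$ affinely for every open $B$ of positive measure. The measure is *Federer* if it is $D$-Federer near almost every point, for some $D$.

A smooth map is *nondegenerate in $\mathcal L$* if at almost every point its derivatives span the linear part of $\mathcal L$. Such maps are good and nonplanar [K, Lemma 1.2]. Hence Theorem 0.2 is a special case of the following.

**Theorem 1.2.** *Let $\mu$ be a Federer measure on a Besicovitch space, and let $(\mathbf f,\mu)$ be good and nonplanar in $\mathcal L$. Then (0.2) and (0.3) hold at $\mathbf y=\mathbf f(x)$ for $\mu$-almost every $x$.*

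We will use two standard packing facts. Let $\mathcal C\subset\mathbb R^{n+1}$ be a symmetric convex body containing $N$ integer points.

**(P1)** For $K\ge1$, the body $K\mathcal C$ contains at most $(5K)^{n+1}N$ integer points. Indeed, it is covered by $(4K+1)^{n+1}$ translates of $\frac12\mathcal C$, each containing at most $N$ of them.

**(P2)** If $N>1$, there is $T\ge1$ such that $T^{-1}\mathcal C$ contains a nonzero integer point and $N\le(3T)^{n+1}$. Indeed, for the largest such $T$, the integer translates of $(2T)^{-1}\mathcal C$ have disjoint interiors.

## 2. Empty levels and quantitative nondivergence

Fix $\mathcal A$, $\rho>0$ and $R\ge8$, and put $\eta_j=\rho R^{-j}$. We say that *level $j$ is occupied at $x$* if
$$\eta_{j+1}<|F(x)|\le\eta_j\quad\text{for some }F\in\mathcal A,$$
and that it is *empty* otherwise. We will show that an empty level above a small value is rare, and that many occupied levels force a large sumset.

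The covering by maximal balls in the first lemma is taken from [KM] and [K, §2]. The difference is that an empty level takes the place of a marked flag, so that no induction is needed.

**Lemma 2.1.** *Let $X,\mu,B,\mathcal A$ be as in Theorem 1.1. Let $G$ be the set of $x\in B\cap\operatorname{supp}\mu$ at which level $j$ is empty, and for which some $F_x\in\mathcal A$ satisfies $|F_x(x)|\le\eta_{j+1}$ and $\|F_x\|_{\mu,B}>\eta_j$. Then*
$$\mu(G)\le CbD^2R^{-\alpha}\mu(B).$$

*Proof.* Let $r_0$ be the radius of $B$. For $x\in G$, let $r_x$ be the supremum of those $r\le2r_0$ for which $\|F_x\|_{\mu,B(x,r)}\le\eta_j$. Continuity gives $r_x>0$, and $B\subset B(x,2r_0)$ gives $r_x<2r_0$. Put $B_x=B(x,r_x)$. Then $3B_x\subset7B$ and
$$\|F_x\|_{\mu,B_x}\le\eta_j<\|F_x\|_{\mu,3B_x}.$$

Take $y\in G\cap B_x$. Then $|F_x(y)|\le\eta_j$. Level $j$ is empty at $y$, so in fact $|F_x(y)|\le\eta_{j+1}$. Goodness on $3B_x$ now gives
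$$\mu(G\cap B_x)\le CR^{-\alpha}\mu(3B_x)\le CDR^{-\alpha}\mu(B_x).$$
Cover $G$ by balls $B_x$ with multiplicity at most $b$. They lie in $3B$, so their measures add up to at most $bD\mu(B)$. ∎

**Lemma 2.2.** *Let $\mathcal A=-\mathcal A\ni0$ be any finite set of functions, and let $x$ be a point.*

*(a) If the levels $0,\dots,k-1$ are all occupied at $x$, then $\#\Sigma_{kR^2}\mathcal A\ge R^{k-1}$.*

*(b) If some $k$ distinct levels are occupied at $x$, then $\#\Sigma_{kR^2}\mathcal A\ge(R/4)^k$.*

*Proof.* For each occupied level $j$, choose $F_j\in\mathcal A$ with $\eta_{j+1}<F_j(x)\le\eta_j$.

(a) Given $t\in[0,\rho]$, subtract from it the largest possible multiple of $F_0(x)$, then of $F_1(x)$, and so on. The remainder after step $j$ lies in $[0,\eta_j)$, so each multiplier is at most $R^2$. Hence $[0,\rho]$ is covered by the intervals $[F(x),F(x)+\eta_{k-1}]$ with $F\in\Sigma_{kR^2}\mathcal A$. At least $\rho/\eta_{k-1}=R^{k-1}$ such intervals are needed.

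(b) Replace $F_j$ by $aF_j$, with a positive integer $a<R$, so that $\eta_j/2<F_j(x)\le\eta_j$. The sums $\sum c_jF_j$ with integers $0\le c_j<R/4$ lie in $\Sigma_{kR^2}\mathcal A$. They take distinct values at $x$, because $\frac R4\sum_{i>j}\eta_i<\eta_j/2$. ∎

*Proof of Theorem 1.1.* By (0.1) and Lemma 2.2(a), at each point some level $j<k$ is empty. So, up to a null set, the set in the theorem is covered by the $k$ corresponding sets $G$ of Lemma 2.1. ∎

For example, let $\mathcal A$ consist of the integer polynomials of degree at most $n$ and height at most $H$. With $R=H^\varepsilon$, condition (0.1) holds for a bounded $k$ with $R^k=H^{n+1+O(\varepsilon)}$. Take $\rho\asymp H$ and apply the Borel–Cantelli lemma over dyadic $H$. This proves Mahler's conjecture.

## 3. An application to affine subspaces

In this section we prove Theorem 1.2. It suffices to work in a ball $B$ such that, on $7B$, the measure is $D$-Federer, $\mathbf f$ is bounded, and all the functions $\mathbf v\circ\mathbf f$ are $(C,\alpha)$-good. By nonplanarity,
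$$\|\mathbf v\circ\mathbf f\|_{\mu,B}\asymp\|\mathbf v\|_{\mathcal L}.$$
Implied constants may depend on these data.

**Proposition 3.1.** *There is $c>0$ with the following property. Let $\mathcal C$ be a symmetric convex body containing $N$ integer points, let $h>0$, and let $R\ge\max(8,\log N)$. Then, outside a subset of $B$ of measure $\ll R^{-\alpha}\log 2N$,*
$$|\mathbf v(\mathbf f(x))|>hR^{-c}/N\quad\text{for all }\mathbf v\in\mathcal C\cap\mathbb Z^{n+1}\text{ with }\|\mathbf v\|_{\mathcal L}>h/2.$$

*Proof.* Let $\mathcal A=\{\mathbf v\circ\mathbf f:\mathbf v\in\mathcal C\cap\mathbb Z^{n+1}\}$, and let $k$ be the least positive integer with
$$R^{k-1}>(5kR^2)^{n+1}N.$$
By (P1), condition (0.1) holds. We have $k\ll\log2N\ll R$, so the minimality of $k$ gives $R^k\le R^{O(1)}N$. Apply Theorem 1.1 with $\rho$ equal to a small constant times $h$. ∎

*Proof of (0.2).* Let $h$ be a value of $\|\mathbf v\|_{\mathcal L}$ at which the minimum defining $\Psi_{\mathcal L}(H/2)$ is attained. The $N(H/2,h)\ge3$ corresponding vectors take values $O(h)$ at $\mathbf y$. Two of these values differ by $O(h/N(H/2,h))$, and the difference of the two vectors gives the upper bound. This holds at every $\mathbf y\in\mathcal L$.

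For the lower bound, let $H=2^t$. Call $h\in2^{\mathbb Z}$ *relevant* if $h/2<\|\mathbf v\|_{\mathcal L}\le h$ for some $\mathbf v$ with $\|\mathbf v\|\le H$. There are only $O(t)$ relevant values. Indeed, take every third one, say $l$ in all, and a vector for each. The seminorms of these vectors decrease by factors at least $4$, so their subset sums are distinct. Thus $2^l\le(2lH+1)^{n+1}$.

For each relevant $h$, apply Proposition 3.1 to the body $\{\|\mathbf v\|\le H,\ \|\mathbf v\|_{\mathcal L}\le h\}$, with $R=t^{2+4/\alpha}$. Note that $h/N(H,h)\ge\Psi_{\mathcal L}(H)$. We get
$$\psi_{\mathbf f(x)}(H)\ge\Psi_{\mathcal L}(H)\,t^{-O(1)}$$
outside a set of measure $O(t^{-2})$. The Borel–Cantelli lemma and the monotonicity of $\psi_{\mathbf y}$ and $\Psi_{\mathcal L}$ finish the proof. ∎

**Lemma 3.2.** *Let $w>\max(n,\omega(A))$. Whenever $N(H,h)>1$,*
$$hH^w\gg1\qquad\text{and}\qquad N(H,h)\ll(hH^w)^{\frac{n+1}{w+1}}.$$

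*Proof.* We have $\|\mathbf v\|_{\mathcal L}\gg\|\mathbf v\|^{-w}$ for all nonzero integer $\mathbf v$. For the vector given by (P2) this reads $h/T\gg(H/T)^{-w}$. Hence $1\le T^{w+1}\ll hH^w$. ∎

*Proof of (0.3).* The lower bounds follow from Dirichlet's theorem and from $|\mathbf v(\mathbf y)|\ll\|\mathbf v\|_{\mathcal L}$. Lemma 3.2 gives $N(H,h)\ll hH^w$. So $\Psi_{\mathcal L}(H)\gg H^{-w}$, and the first formula follows from (0.2).

For the second, take $u>\max(1,\omega^\times_{\mathcal L}/n)$, so that $\|\mathbf v\|_{\mathcal L}\gg\Pi_+(\mathbf q)^{-u}$ for all nonzero $\mathbf v$. Let $H_1,\dots,H_n\ge1$ be powers of $2$, with product $\Pi=2^t$. Suppose that the body
$$\mathcal C=\{|q_i|\le H_i\ \ (1\le i\le n),\ \ \|\mathbf v\|_{\mathcal L}\le h\}$$
contains $N>1$ integer points. Then $h\gg\Pi^{-u}$. We claim that
$$N\ll h\,\Pi^u.\tag{3.1}$$

For each $\mathbf q$ there are at most $2h+1$ possible values of $p$. So (3.1) is clear if $h\ge1/4$, and it is also clear if $N\le3^n$. In the remaining case $\mathbf q$ determines $\mathbf v$. Cut $\prod[-H_i,H_i]$ into fewer than $N$ congruent boxes, with sides at least $1$ and volume $O(\Pi/N)$. Two of our vectors have $\mathbf q$ in the same box. Their difference has $\Pi_+\ll\Pi/N$ and seminorm at most $2h$. Hence $h\Pi^u\gg N^u\ge N$, proving (3.1).

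A vector with $|\mathbf v(\mathbf f(x))|\le1$ and $|q_i|\le H_i$ has $\|\mathbf v\|_{\mathcal L}\ll\Pi$. So for each $t$ we need only $O(t^n)$ bodies $\mathcal C$ with dyadic $h$. Apply Proposition 3.1 to each of them, with $R$ a large power of $t$. By (3.1) and the Borel–Cantelli lemma, $\omega^\times(\mathbf f(x))\le nu$ almost everywhere. ∎

## 4. Two counterexamples

Let $s\in\{1,2\}$ and $n=s+1$. Consider the hyperplanes $\mathcal L=\{(\mathbf x,\tilde{\mathbf x}\mathbf a)\}$, with $\mathbf a\in\mathbb R^{s+1}$. Writing $\mathbf v=(\mathbf p,q)\in\mathbb Z^{s+1}\times\mathbb Z$, we have $\mathbf v(\mathbf y)=\tilde{\mathbf x}(\mathbf p+q\mathbf a)$ on $\mathcal L$. Put $Q_k=2^{12^k}$.

**Lemma 4.1.** *Given $\mathbf u_k\in\mathbb R^{s+1}$ with $1\le\|\mathbf u_k\|\le Q_k$, there are $\mathbf a$ and $\mathbf u_k'=\mathbf u_k+O(1/Q_k)$ such that $\{\mathbf x:(\mathbf x,\tilde{\mathbf x}\mathbf a)\in\mathcal W\}$ contains*
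$$\limsup_k\{\mathbf x:|\tilde{\mathbf x}\mathbf u_k'|\le1\}$$
*and differs from it by a null set.*

*Proof.* Start with $\mathbf r_1=(1/Q_1,0,\dots,0)$. Choose $\mathbf r_{k+1}\in Q_{k+1}^{-1}\mathbb Z^{s+1}$ within $1/Q_{k+1}$ of $\mathbf r_k+Q_k^{-11}\mathbf u_k$, with an odd numerator in its first coordinate. Let $\mathbf a=\lim\mathbf r_k$ and $\mathbf v_k=(\mathbf p_k,Q_k)$, where $\mathbf p_k=-Q_k\mathbf r_k$. Then $\mathbf v_k$ is primitive, $\|\mathbf p_k\|<Q_k$, and
$$\mathbf u_k':=Q_k^{10}(\mathbf p_k+Q_k\mathbf a)=\mathbf u_k+O(1/Q_k).$$
So $\mathbf v_k$ solves the inequality defining $\mathcal W$ exactly when $|\tilde{\mathbf x}\mathbf u_k'|\le1$. A multiple of $\mathbf v_k$ is a solution only if $\mathbf v_k$ is one. Infinitely many multiples of a fixed $\mathbf v_k$ are solutions only on a null set.

Now let $\mathbf v=(\mathbf p,q)$ have large norm $H$ and be a multiple of no $\mathbf v_k$. Take the least $k$ with $Q_k^8\ge H$, so that $Q_k<H^{3/2}$. Then
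$$1\le\|Q_k\mathbf p-q\mathbf p_k\|\le Q_k\|\mathbf p+q\mathbf a\|+2HQ_k^{-9},$$
and so $\|\mathbf p+q\mathbf a\|\gg H^{-3/2}$. In a bounded region, such a $\mathbf v$ is therefore a solution on a set of measure $O(H^{-17/2})$. There are $O(H^3)$ vectors of norm $H$. By the Borel–Cantelli lemma, they contribute only a null set. ∎

*Proof of Theorem 0.3.* (a) Take $s=1$ and $\mathbf u_k=k(-x_k,1)$, with $x_k\in[0,1]$. Up to a null set, the set in the lemma is $\limsup B(x_k,1/k)$.

Choose finite unions of intervals $S_j\subset[0,1]$ with $\lambda(S\triangle S_j)<2^{-j}$. Since $\sum1/k=\infty$, we can cover $S_j$ by a block of consecutive intervals $B(x_k,1/k)$ centered in $S_j$. Start this block so late that its union exceeds $S_j$ by measure at most $2^{-j}$, and put $x_k=0$ between blocks. The limsup is then $S$, up to a null set.

(b) Take $s=2$ and $\mathbf u_k=k^2(t_k^2,-2t_k,1)$. Choose $t_k\in[0,1]$ so that every point of $[0,1]$ lies in infinitely many of the intervals $B(t_k,1/(2k))$. The strips $\{|\tilde{\mathbf x}\mathbf u_k'|\le1\}$ have width $O(k^{-2})$, so their limsup is null. On the other hand, at $\mathbf x=(x,x^2)$ with $x\in[0,1]$ we have
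$$\tilde{\mathbf x}\mathbf u_k'=k^2(x-t_k)^2+o(1).$$
This lies in $[-1,1]$ for infinitely many $k$. ∎

In (a), $\|\mathbf v_k\|=Q_k$ and $\|\mathbf v_k\|_{\mathcal L}\sim kQ_k^{-10}$, whatever $S$ is. So the sizes of the good approximations to $A$ do not even distinguish null sets from sets of full measure in $[0,1]$.

## 5. Computing Hausdorff dimension

Fix $v>\omega(\mathcal L)$ and put $\sigma_0=(n+1)/(v+1)<1$. Let $W_v$ be the set of parameters $x$ for which $|\mathbf v(\mathbf f(x))|<\|\mathbf v\|^{-v}$ has infinitely many solutions. We write $\mathcal H^\sigma_\infty$ for Hausdorff content, and treat curves first.

The upper bound has the shape of Kaufman's projection theorem, whose version for nondegenerate curves is due to Zahl [Z]. Here the additive structure allows an elementary proof: the exceptional set can branch only at occupied levels.

**Proposition 5.1.** *Let $\mathbf f:I\to\mathcal L$ be smooth on a compact interval. Suppose that the Wronskian of $1,f_1,\dots,f_s$ does not vanish on $I$. Then $\dim W_v\le\sigma_0$.*

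*Proof.* Fix $\sigma\in(\sigma_0,1)$ and an integer $k$ with
$$k(\sigma-\sigma_0)\ge2n+3+4s.$$
For $H,h$ powers of $2$, let $E$ be the set of $x\in I$ for which some $\mathbf v$ satisfies
$$\|\mathbf v\|\le H,\qquad h/2<\|\mathbf v\|_{\mathcal L}\le h,\qquad |\mathbf v(\mathbf f(x))|\le(H/2)^{-v}.$$
Fix $w\in(\omega(\mathcal L),v)$. If $E\ne\varnothing$, then $H^{-w}\ll h\ll H$, which leaves $O(\log H)$ values of $h$. It therefore suffices to show that $\mathcal H^\sigma_\infty(E)\ll H^{-\varepsilon}$ for some fixed $\varepsilon>0$.

*Step 1: few levels are occupied.* Take $\rho=h$, and define $R$ by $\eta_k=(H/2)^{-v}$. Then $R^k\asymp hH^v\gg H^{v-w}$. Let $\mathcal A$ consist of the functions $\mathbf v\circ\mathbf f$ with $\|\mathbf v\|\le H$ and $\|\mathbf v\|_{\mathcal L}\le h$. Let $S(x)\subset\{0,\dots,k-1\}$ be the set of levels occupied at $x$.

By Lemma 2.2(b), (P1), and Lemma 3.2 applied with the exponent $v$,
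$$(R/4)^{\#S(x)}\ll R^{2n+2}N(H,h)\ll R^{2n+2+\sigma_0k}.$$
So for large $H$ we have $\#S(x)\le\sigma_0k+2n+3$.

*Step 2: from levels to distances.* For $x\in E$, fix $F_x=\mathbf v\circ\mathbf f$ as in the definition of $E$. Let $c_i$ be its Taylor coefficients at $x$. We have $|c_0|\le\eta_k$, so the Wronskian condition gives $\max_{1\le i\le s}|c_i|\asymp h$. Put
$$\Phi(r)=\max_{1\le i\le s}|c_i|r^i,$$
and define $r_j=r_j(x)$ and $a_j$ by $\Phi(r_j)=\eta_j$ and $r_j/r_{j+1}=R^{a_j}$. The function $\log\Phi$ is convex and piecewise linear in $\log r$, with slopes in $\{1,\dots,s\}$. Hence
$$r_0\asymp1,\qquad 1/s\le a_0\le a_1\le\dots\le a_{k-1}\le1.\tag{5.1}$$

Call $j$ *regular* if $1\le j\le k-2$ and $\Phi$ is a single monomial on $[r_{j+2},r_{j-1}]$. At most $3s$ indices $j<k$ are irregular.

Let $j$ be regular, and let $r=|y-x|\in[r_{j+1},r_j]$. The other monomials are at most $R^{-1/s}\Phi(r)$, and $|c_0|\le\Phi(r)/R$. The Taylor remainder is $O(hr^{s+1})=O(r\Phi(r))$, with $r\ll R^{-1/s}$. So $|F_x(y)|=(1+o(1))\Phi(r)$ as $H\to\infty$. Consequently,
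$$2r_{j+1}\le|y-x|\le r_j/2\quad\Longrightarrow\quad j\in S(y).\tag{5.2}$$

*Step 3: covering.* Split $E$ according to $S(x)$, the set of irregular indices, and the integers $\lfloor\log_2r_j(x)\rfloor$ for $0\le j\le k$. There are $O((\log H)^{k+1})$ classes. Fix a class $E'$, and let $r_j,a_j$ be the numbers attached to one of its points. Let $S'$ be the union of $S(x)$ and the irregular indices, so that
$$\#S'\le\sigma k-s.$$

Let $\nu_j$ be the least number of intervals of length $r_j$ needed to cover $E'$. Then $\nu_0\ll1$, and always $\nu_{j+1}\ll R^{a_j}\nu_j$. If $j\notin S'$, then by (5.2) no distance between points of $E'$ lies in $[4r_{j+1},r_j/4]$. In that case $\nu_{j+1}\ll\nu_j$. It follows that, for $1\le J\le k$,
$$\mathcal H^\sigma_\infty(E')\le\nu_Jr_J^\sigma\ll R^{T_J},\qquad\text{where}\quad T_J=\sum_{j<J}a_j\big(1_{S'}(j)-\sigma\big).$$

Put $\beta_J=1/a_{J-1}-1/a_J$ for $1\le J<k$, and $\beta_k=1/a_{k-1}$. By (5.1), these numbers are nonnegative and their sum is at most $s$. Summation by parts gives
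$$\sum_{J=1}^k\beta_JT_J=\#S'-\sigma k\le-s.$$
So $T_J\le-1$ for some $J$, and $\mathcal H^\sigma_\infty(E')\ll1/R\ll H^{-(v-w)/k}$. Summing over the classes completes the proof. ∎

The lower bound rests on the following form of the mass transference principle of Beresnevich and Velani [BV]. A general statement of this kind is due to He [He]; we include a proof.

**Lemma 5.2.** *Let $0<\sigma<1$, let $I_0$ be a dyadic interval, and let $U_1\supset U_2\supset\cdots$ be open sets. Suppose there is $c>0$ such that $\mathcal H^\sigma_\infty(U_i\cap I)\ge c|I|$ for all $i$ and all intervals $I\subset I_0$. Then $\mathcal H^\sigma(I_0\cap\bigcap_iU_i)>0$.*

*Proof.* Suppose not. Cover $I_0\cap\bigcap U_i$ by disjoint dyadic intervals $J\subset I_0$ with $\sum|J|^\sigma<|I_0|^\sigma$. For dyadic $I$, put $\Theta(I)=\sum_{J\subset I}|J|^\sigma$. Call $I$ *light* if it lies in no $J$ and $\Theta(I)<|I|^\sigma$. Thus $I_0$ is light.

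Let $I$ be light, and let $i$ be given. Since $\sum_{J\subset I}|J|<|I|$, a subset of $I$ of positive measure meets no $J$. The measure with mass $|J|^\sigma$ at the midpoint of each $J$ is singular, so it has density zero almost everywhere. Hence some dyadic $I'\subset I$ lies in no $J$ and satisfies $\Theta(I')<c|I'|$.

The maximal dyadic $K\subset I'$ with $\Theta(K)\ge|K|^\sigma$ satisfy $\sum|K|^\sigma<c|I'|$. So they miss a point of $U_i$ in the interior of $I'$. All dyadic subintervals of $I'$ containing this point are light. Thus $I$ contains arbitrarily short light intervals whose closures lie in $U_i\cap\operatorname{int}I$.

Iterating, we get a point of $I_0\cap\bigcap U_i$ which lies in arbitrarily short light intervals. It belongs to no $J$, a contradiction. ∎

**Proposition 5.3.** *Let $\mathbf f:I\to\mathbb R^n$ be $C^1$, with $f_1(x)=x$. Then $\mathcal H^{\sigma_0}(W_v)>0$.*

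*Proof.* Let $U_i$ be the set of $x$ such that $|\mathbf v(\mathbf f(x))|<\|\mathbf v\|^{-v}$ for some $\mathbf v$ with $\|\mathbf v\|\ge i$. Then $W_v=\bigcap U_i$. Fix a dyadic interval $I_0$ of length at most $1$ in the interior of the domain. We check the hypothesis of Lemma 5.2 for an interval $I\subset I_0$. Implied constants will not depend on $i$ or $I$.

If $x\notin U_i$ and $0<\|\mathbf v\|<i$, then $\mathbf v$ has a multiple of norm in $[i,2i)$, whence $|\mathbf v(\mathbf f(x))|\ge(2i)^{-v-1}$. Therefore
$$\psi_{\mathbf f(x)}(Y)\ge Y^{-v}\quad\text{for all }x\notin U_i\text{ and }Y\ge4i^2.\tag{5.3}$$

Let $H$ be large in terms of $i$ and $I$. Consider the vectors with $H/2\le q_1\le H$ and $|q_l|\le c_0H$ for $l\ge2$. For a small constant $c_0$, the derivative of $\mathbf v\circ\mathbf f$ lies in $[H/4,2H]$ on $I_0$. Let $\mathcal V$ be the set of those vectors for which $\mathbf v\circ\mathbf f$ has a root in the middle third of $I$. Then $\#\mathcal V\gg H^{n+1}|I|$. All these vectors have norm at most some $H'\asymp H$, and their roots lie in $U_i$.

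Cover $U_i\cap I$ by open intervals $J$. Merging those that overlap does not increase $\sum|J|^{\sigma_0}$, so we may assume that they are disjoint. We may also assume that each is shorter than $|I|/3$, since otherwise there is nothing to prove. We claim that the number $N_J$ of vectors of $\mathcal V$ with root in $J$ satisfies
$$N_J\ll H^{n+1}|J|^{\sigma_0}.\tag{5.4}$$

If $|J|>1/H$, then each $\mathbf q$ allows $O(H|J|)$ values of $p$, and (5.4) follows.

Suppose that $|J|\le1/H$ and $N_J>0$. An endpoint $x$ of $J$ lies in $I$ and is not covered, so $x\notin U_i$. The vectors counted by $N_J$ lie in the body
$$\{\|\mathbf v\|\le H',\ |\mathbf v(\mathbf f(x))|\le\eta\},\qquad\text{where }\eta=2H|J|\le2.$$
Take $T$ from (P2), so that $\psi_{\mathbf f(x)}(H'/T)\le\eta/T$. If $H'/T<4i^2$, then $\psi_{\mathbf f(x)}(4i^2)\le8i^2/H'$, which contradicts (5.3) for large $H$. So (5.3) applies with $Y=H'/T$ and gives $T^{v+1}\ll\eta H^v$. This proves (5.4).

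Summing (5.4) over $J$ gives $\sum|J|^{\sigma_0}\gg|I|$, as required. ∎

*Proof of Theorem 0.4.* Let $\mathbf f:U\to\mathcal M$ be an analytic chart on an open box in $\mathbb R^d$. Its image spans $\mathcal L$. We first show that
$$\dim W_v\le d-1+\sigma_0.\tag{5.5}$$
For $d=1$, the Wronskian has isolated zeros, and Proposition 5.1 applies away from them.

Let $d\ge2$. Choose $s+1$ points of $U$ with distinct first coordinates and affinely independent images. By Weierstrass approximation, the graph of some polynomial map $\gamma$ of $x_1$ passes close to these points and stays in $U$ between them. Then $\mathbf f$ spans $\mathcal L$ along this graph.

Precompose $\mathbf f$ with the diffeomorphism $(x_1,x')\mapsto(x_1,x'+\gamma(x_1))$, which turns the graph into a line segment. The Wronskian of $1,f_1,\dots,f_s$ at a point $x$ in a direction $e$ is now an analytic function of $(x,e)$, on a connected domain, and it is not identically zero. So on almost every line it has only isolated zeros. By Proposition 5.1, almost every line meets $W_v$ in a set of dimension at most $\sigma_0$.

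If (5.5) failed, $W_v$ would contain a compact set of positive finite $\mathcal H^{d-1+\sigma}$-measure, for some $\sigma\in(\sigma_0,1)$. By the slicing theorem [Mt, Theorem 10.10], a set of lines of positive measure would meet it in dimension $\sigma$. This proves (5.5).

Next choose a chart in which $f_1(x)=x_1$, permuting the coordinates of $\mathbb R^n$ if necessary. Proposition 5.3 applies on every line parallel to the first axis. Hence $\mathcal H^{d-1+\sigma_0}(W_v)>0$, by [Mt, Theorem 7.7].

By (5.5), the sets $W_{v'}$ with $v'>v$ are null for this measure. So $\{\omega=v\}$ has dimension at least $d-1+\sigma_0$. Finally, $\{\omega\ge v\}\subset W_{v'}$ for all $v'\in(\omega(\mathcal L),v)$. Applying (5.5) and letting $v'\to v$ gives the upper bound. ∎

## 6. Polynomials of unbounded degree

In degree $m$ we have $\alpha=1/m$, so Lemma 2.1 is useful only when $R$ is exponential in $m$. Integer multipliers of that size would be too expensive in Lemma 2.2. We will use polynomial multipliers instead.

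*Proof of Theorem 0.5.* For each fixed $m$, the assertion follows from Theorem 1.2 applied to the monomials of degree at most $m$. So we may fix a small $\delta>0$ and assume that $m\ge1/\delta$. We work in a ball $B\subset\mathbb R^d$ on which $|x_1|$ is bounded away from $0$ and from $1$.

Let $m$ run through the numbers $\lceil(1+\delta)^i\rceil$, and let $H$ run through the powers of $2$. Put
$$Y=mH,\qquad\Lambda=\log\log Y,\qquad T=(1+C_1\delta)\,n_m\log(m^{d+1}H),$$
where $C_1=C_1(d)$ is a large constant. Throughout, $Y$ is large in terms of $\delta$ and $B$. Note that $\sum(\log Y)^{-3}<\infty$, the sum being over our pairs $(m,H)$.

Let $\mathcal A$ be the set of integer polynomials of degree at most $m$ and height at most $H$. Its nonzero elements satisfy $\|P\|_B>\rho:=e^{-C_2m}$, for some $C_2=C_2(B)$. Put
$$R=(\log Y)^{4m},\qquad k=\lceil T/\log R\rceil.$$
Since $T\ge m\log Y$, we have $\rho R^{-k}\ge e^{-(1+2\delta)T}$.

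Let $E$ be the set of $\mathbf x\in B$ at which some nonzero $P\in\mathcal A$ has $|P(\mathbf x)|\le\rho R^{-k}$. It suffices to prove that
$$\lambda(E)\ll(\log Y)^{-3}.\tag{6.1}$$
The theorem then follows from the Borel–Cantelli lemma, on rounding the degree and the height upwards and letting $\delta\to0$.

*Step 1: most levels are occupied.* By Lemma 2.1, each level $j<k$ is empty on a subset of $E$ of measure $O((\log Y)^{-4})$. By Markov's inequality, after removing from $E$ a set of measure $O((\log Y)^{-4})$, at least $(1-\delta)k$ of these levels are occupied at each remaining point.

*Step 2: multipliers.* Suppose that $R>Y^\delta$, so that $m>\Lambda^2$. We claim that, outside a set of measure $O((\log Y)^{-3})$, the following holds:

$(*)$ For each $t\in[R^{-2},1]$ there is $G\in\mathbb Z[X_1]$ with $|G(x_1)|\asymp t$, of degree at most $\delta m$ and height at most $Y^\delta$, and with at most $m$ nonzero terms.

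Put $m'=\lfloor m/\Lambda^{3/2}\rfloor$. Let $\mathcal A'$ be the set of polynomials in $\mathbb Z[X_1]$ of degree at most $m'$ and height at most $Y^\delta$. For this family use the parameters
$$\rho'=e^{-C_2m'},\qquad R'=(\log Y)^{4m'},\qquad k'=\lceil3m/m'\rceil\ll\Lambda^{3/2}.$$
By the box principle, at each point of $B$ some nonzero $G\in\mathcal A'$ has
$$|G(x_1)|\le e^{O(m')}Y^{-\delta m'}\le\rho'R^{-4}\le\rho'R'^{-k'}.$$
So by Lemma 2.1, outside a set of measure $O(k'(\log Y)^{-4})$, all the levels $j<k'$ of $\mathcal A'$ are occupied.

At such a point, also using the polynomial $1$, we find values $|G(x_1)|$ with $G\in\mathcal A'$ on both sides of $t$, each within a factor $e^{O(m'\Lambda)}$ of $t$. Take the upper value if $|x_1|<1$ and the lower one if $|x_1|>1$. Multiply the corresponding $G$ by a suitable $X_1^i$, with $i\ll m'\Lambda$. Since $m'\Lambda\le m/\sqrt\Lambda$, this proves $(*)$.

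*Step 3: counting.* Let $\mathcal A^+$ be the set of integer polynomials of degree at most $(1+\delta)m$ and height at most $mHY^\delta$. Put
$$l=\lceil\log R/(\delta\log Y)\rceil,\qquad\beta=R^{1/l}.$$
Then $\min(R,Y^{\delta/2})\le\beta\le Y^\delta$, and $kl\le m^dY^\delta$. Call the levels defined by $\mathcal A^+$, $\rho$ and $\beta$ *fine levels*.

Suppose that some point $\mathbf x\in E$ was removed in neither step. If $l=1$, each occupied level is also an occupied fine level. If $l>1$ and $F\in\mathcal A$ occupies level $j$, then by $(*)$ the products $FG\in\mathcal A^+$ occupy all $l$ fine levels inside level $j+1$. In both cases, at least $(1-\delta)kl$ fine levels are occupied at $\mathbf x$. Lemma 2.2(b) gives
$$\log\#\Sigma_{kl\beta^2}\mathcal A^+\ge(1-\delta)kl\log(\beta/4)\ge(1-2\delta)T.$$

On the other hand, the polynomials in this sumset have degree at most $(1+\delta)m$ and height at most $m^{d+1}HY^{4\delta}$. So the left side is at most
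$$\big(1+O_d(\delta)\big)\,n_m\log(m^{d+1}H).$$
For large $C_1$ and small $\delta$ this is a contradiction. Hence every point of $E$ was removed, which proves (6.1). ∎

## 7. Generalizations and open questions

**7.1.** Some power of the logarithm is needed in (0.2), already by Groshev's theorem in $\mathbb R^n$. We have not tried to find the best one. In particular, (0.2) does not decide the exact Groshev-type conjecture of [K, §6.5]. The examples of §4 suggest that the best power depends on the order of contact of $\mathcal M$ with the hyperplanes of $\mathcal L$.

**7.2.** Lemma 2.1 makes sense for the norms of vector-valued functions, but Lemma 2.2 then gains only one dimension at each level. Is there a sharp form of Theorem 0.1 for systems of linear forms?

**7.3.** Can $m^{d+1}$ in Theorem 0.5 be replaced by a constant?
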